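# Dynamical Debye screening and Landau damping for the spherically symmetric Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear Vlasov–Poisson system on $\mathbb R^3$ with Coulomb interaction, a uniform ion background and a fixed point charge of any size and sign. The plasma at infinity may be Maxwellian. We prove that the field of every spherically symmetric solution of finite relative energy approaches the set of stationary fields as $t\to\infty$, and that each of these is exponentially screened at the Debye length. No smallness is required. We also prove that the screened state of Arroyo-Rabasa and Winter is asymptotically stable under spherically symmetric perturbations, and that it forms dynamically when a small repulsive charge is placed in a homogeneous plasma. For zero charge, this gives nonlinear Landau damping of spherically symmetric perturbations of the Maxwellian on $\mathbb R^3$.

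## 1. Introduction and results

For $\theta\in\mathbb R$, consider
$$
\partial_tf+v\cdot\nabla_xf-\nabla_x\phi\cdot\nabla_vf=0,\qquad -\Delta\phi=\rho-1+\theta\delta_0,\qquad \rho=\int_{\mathbb R^3}f\,dv. \tag{1.1}
$$
At infinity the plasma has the probability density $\mu(v)=F(|v|^2/2)$. As in [1], we assume throughout that
$$
F\in C^1(0,\infty),\qquad F'<0,\qquad |F(a)|+|F'(a)|\le C(1+a)^{-2}.
$$
The Debye length is $1/\kappa$, where $\kappa^2=\int\mu|v|^{-2}dv$. For a Maxwellian it is the square root of the temperature.

Debye's principle says that a plasma starting from $f=\mu$ rearranges itself so as to screen the charge. This initial value problem is the starting point of [1], where its behavior as $t\to\infty$ is left open.

### Previous results

*Screening.* For $\theta>0$, Arroyo-Rabasa and Winter [1] constructed a radial stationary solution
$$
f_*=F(|v|^2/2+Q),\qquad \phi=Q,\qquad 0\le Q\le C_\theta|x|^{-1}\exp(-\kappa|x|). \tag{1.2}
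$$
For $\theta=0$ we set $Q=0$ and $f_*=\mu$. Winter [2] showed that attractive charges admit infinitely many stationary solutions. The onset of screening in time has been studied for the linearized equation; see [3]. Nonlinear long-time results with a point charge concern perturbations of vacuum [4], or a fast charge in a plasma whose interaction is already screened [5].

*Landau damping on $\mathbb R^3$, with $\theta=0$.* The linearized Coulomb problem has very weakly damped plasma oscillations [6, 7, 8]. Nonlinear damping of small smooth perturbations is known for screened interactions [9, 10] and for a relativistic Vlasov–Klein–Gordon model [11]. For the Coulomb interaction, Ionescu, Pausader, Wang and Widmayer [12] proved it near the Poisson equilibrium $\pi^{-2}(1+|v|^2)^{-2}$. See [13] for a second proof and [14] for two dimensions. The Maxwellian case is recorded as open in [15], and I know of no earlier result for it even in spherical symmetry. Radial global existence without a point charge was studied in [16].

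### Setting

A function is *radial* if it is invariant under $(x,v)\mapsto(Ox,Ov)$ for all $O\in O(3)$. Write
$$
r=|x|,\quad w=x\cdot v/r,\quad \ell=|x\wedge v|,\quad e=|v|^2/2,\quad q=\theta/4\pi .
$$
For radial $f$, the potential and the outward force are $\phi=q/r+\psi$ and $E=q/r^2+u$, where
$$
u(r)=r^{-2}\int_0^r(\rho-1)\tau^2d\tau,\qquad \psi(r)=\int_r^\infty u\,d\tau .
$$
The radial current is $j=\int w(f-\mu)\,dv$. Lebesgue norms are taken on $\mathbb R^3$ or $\mathbb R^6$.

Extend $F$ by $F(a)=F(0)-a$ for $a<0$. Then $F:\mathbb R\to(0,\infty)$ is a decreasing Lipschitz bijection. Put
$$
g(y)=\int F(e+y)\,dv,\qquad\text{so that}\qquad g'(y)=-4\pi\int_0^\infty \frac{F(a+y)}{\sqrt{2a}}\,da .
$$
Thus $g'$ is negative and locally Lipschitz, $g(0)=1$ and $g'(0)=-\kappa^2$. Define
$$
s(y,a)=\int_{F(a)}^y\big(a-F^{-1}(z)\big)dz\ \ge 0\qquad(y\ge0,\ a\in\mathbb R),
$$
$$
\mathcal H(f)=\iint s(f,e)\,dx\,dv+\tfrac12\|u\|_2^2,\qquad \mathcal E(f)=\mathcal H(f)+\theta\psi(0).
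$$
For Maxwellian $\mu$ and bounded $f$, $s(f,e)$ is comparable to $f\log(f/\mu)-f+\mu$. We call $f(x,v)$ *admissible* if it is radial, nonnegative and bounded, and $\mathcal H(f)<\infty$.

A *solution* with admissible datum $f_{\rm in}$ is a weak-$*$ continuous family $(f(t))_{t\ge0}$ of admissible functions with $f(0)=f_{\rm in}$ such that:

- the Vlasov equation and charge conservation, $\partial_tu=-j$, hold in distributions on $\{x\ne0\}$;
- $\rho$ is locally bounded on $[0,\infty)\times\{x\ne0\}$;
- $\|f(t)\|_\infty\le\|f_{\rm in}\|_\infty$ and $\mathcal E(f(t))\le\mathcal E(f_{\rm in})$.

A *stationary state* is an admissible function that solves the time-independent Vlasov equation, with its own field, in distributions on $\{x\neq0\}$. We compare potentials in the norm
$$
\|h\|_X=\sup_{r>0}\big(|h(r)|+\min(r,1)|h'(r)|\big).
$$

### Results

**Theorem 1 (relaxation and screening for large data).** *Let $\theta\in\mathbb R$.*

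*(a) Every admissible $f_{\rm in}\le C(1+|v|)^{-4}$ is the datum of a solution.*

*(b) Let $f$ be any solution and let $t_n\to\infty$. There are a subsequence and a stationary state $f_\infty$, with potential $\phi_\infty$, such that*
$$
\sup_{|\tau|\le T}\|\phi(t_n+\tau)-\phi_\infty\|_X\to0\qquad\text{for every }T>0.
$$
*Moreover $\|f_\infty\|_\infty\le\|f_{\rm in}\|_\infty$ and $\mathcal E(f_\infty)\le\mathcal E(f_{\rm in})$.*

*(c) Every stationary state is screened. There is $q_\infty\in\mathbb R$ such that, for every $\beta<3\kappa/2$, as $r\to\infty$,*
$$
r\phi(r)=q_\infty\exp(-\kappa r)+O(\exp(-\beta r)),\qquad \int_{|x|<r}(\rho-1)\,dx=-\theta+O(r\exp(-\kappa r)).
$$

Let $u_*$ be the plasma field of $f_*$, and set
$$
\mathcal H_*(f)=\iint s(f,e+Q)\,dx\,dv+\tfrac12\|u-u_*\|_2^2 .
$$

**Theorem 2 (asymptotic stability).** *For each $M\ge1$ there is $\varepsilon=\varepsilon(F,M)>0$ with the following property. If $0\le\theta\le M$, $\|f_{\rm in}\|_\infty\le M$ and $\mathcal H_*(f_{\rm in})\le\varepsilon^2$, then every solution satisfies*
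$$
\|\phi(t)-Q\|_X\to0\qquad\text{and}\qquad f(t)\to f_*\ \text{ in }L^1_{\rm loc}(\mathbb R^6)\qquad(t\to\infty).
$$

For $\theta=0$ this is nonlinear Landau damping. It needs neither smoothness nor neutrality of the perturbation. By (2.5) below, the fields in Theorems 1(b) and 2 also converge in $L^p(\mathbb R^3)$ for $2<p<15/4$, in the sense that their differences tend to zero.

**Theorem 3 (formation of the Debye cloud).** *Let $f_{\rm in}=\mu$, so that Theorem 1 applies for every $\theta$. There is $\theta_0=\theta_0(F)>0$ such that:*

*(a) if $0<\theta\le\theta_0$, every solution converges to the state (1.2) as in Theorem 2;*

*(b) if $|\theta|\le\theta_0$, every limit potential satisfies*
$$
\Big\|\phi_\infty-\frac{\theta\exp(-\kappa r)}{4\pi r}\Big\|_{H^1}\le C|\theta|^{4/3}.
$$

*Scope.* Spherical symmetry is used essentially; the datum $\mu$ of the screening problem has it. Unlike [12], we obtain no rate of convergence and no scattering statement. For large data or attractive charges, we do not prove that the limit is independent of the subsequence. We do not address uniqueness for the Cauchy problem, and the theorems hold for every solution.

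*Method.* We do not linearize. A time-dependent field changes the energy of the fast particles that cross it. These particles escape and carry away relative entropy, of which there is only a finite amount. So at late times fast particles gain almost no energy. At high speed the gain determines the X-ray transform of $\partial_t\phi$, which must therefore vanish in the limit.

The functional $\mathcal E$ comes from the energy–Casimir method [17]. The escape estimate uses an interaction functional of Glimm–Bony type [18]. The high-speed limit is borrowed from inverse scattering [19]. Lemma 9 is an elementary radial relative of Serre's compensated integrability [20].

## 2. Consequences of finite energy

Since $\partial_as=y-F(a)$, we have
$$
s(y,a+\lambda)=s(y,a)+\lambda y-\int_a^{a+\lambda}F. \tag{2.1}
$$
The Lipschitz bound on $F$ and the inequalities $s(y,a\pm\lambda)\ge0$ give, for $\lambda>0$,
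$$
|y-F(a)|^2\lesssim s(y,a),\qquad |y-F(a)|\le \frac{s(y,a)}\lambda+F(a-\lambda)-F(a+\lambda). \tag{2.2}
$$
In particular,
$$
|f-\mu|\le4|v|^{-2}s(f,e)+F(|v|^2/4). \tag{2.3}
$$
Write $S(x)=\int s(f,e)\,dv$.

**Lemma 4.** *Let $f$ be radial with $0\le f\le M$. With constants depending on $F$ and $M$,*
$$
\int|f-\mu|\,dv\lesssim S^{1/2}+S^{3/5},\qquad \int|v||f-\mu|\,dv\lesssim S^{1/2}+S. \tag{2.4}
$$
*If $f$ is admissible and $\mathfrak h=\mathcal H^{1/2}+\mathcal H^{3/5}$, then*
$$
|u(r)|\lesssim\mathfrak h\min(r^{-4/5},r^{-1}),\qquad \int_r^\infty|u|\,d\tau\lesssim\mathfrak h\,(1+r)^{-1/2}. \tag{2.5}
$$

*Proof.* By (2.2), $\int|f-\mu|\,dv\le S/\lambda+g(-\lambda)-g(\lambda)$. For $S\le1$ take $\lambda=S^{1/2}$. For $S>1$, use boundedness on $|v|\le S^{1/5}$ and (2.3) elsewhere. This proves the first bound.

Taking $\lambda=\alpha|v|$ in (2.2) gives
$$
|v||f-\mu|\le s(f,e)/\alpha+\gamma_\alpha(v),\qquad \gamma_\alpha=|v|\big(F(e-\alpha|v|)-F(e+\alpha|v|)\big). \tag{2.6}
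$$
Let $\mu_0(z)=F(z^2/2)$, so that $\int_0^\infty(1+z)^3|\mu_0'|\,dz<\infty$. For $|v|\ge2\alpha$,
$$
\gamma_\alpha\le|v|\int_{|v|-2\alpha}^{|v|+\alpha}|\mu_0'|\,dz,
$$
and everywhere $\gamma_\alpha\lesssim\alpha|v|^2$. By Fubini, $\int\gamma_\alpha\,dv\lesssim\alpha(1+\alpha)^5$. The choice $\alpha=\min(S^{1/2},1)$ completes (2.4).

For $r\le2$, (2.4) and Hölder's inequality give $r^2|u|\lesssim\mathfrak h r^{6/5}$. For $r\ge2$,
$$
r^2|u(r)|\le\int_{r-1}^r\big(|u|+|\rho-1|\big)\tau^2d\tau\lesssim\mathfrak h r. \tag{2.7}
$$
Finally, $\int_r^\infty|u|\,d\tau\lesssim r^{-1/2}\|u\|_2$. ∎

It follows that $\mathcal H\le2\mathcal E+C$. Hence $\mathcal H$ is bounded along every solution.

**Lemma 5.** *Let $f_n$ be admissible, with $\|f_n\|_\infty+\mathcal H(f_n)$ bounded, and let $f_n\to f$ weak-$*$. Then $f$ is admissible, $j_n\to j$ in distributions, $\|\phi_n-\phi\|_X\to0$, and $\mathcal E(f)\le\liminf\mathcal E(f_n)$.*

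*Proof.* The integral of $s$ is lower semicontinuous by convexity. By (2.6) with $\alpha$ large, the integral of $|v||f_n-\mu|$ over $\{|x|<R,\ |v|>L\}$ tends to zero as $L\to\infty$, uniformly in $n$. So $j_n\to j$ in distributions and $u_n\to u$ pointwise.

By (2.4), $(r^2u_n)'$ is bounded in $L^{5/3}_{\rm loc}$. Thus $u_n\to u$ locally uniformly on $(0,\infty)$. The bounds (2.5) upgrade this to convergence in $X$, and Fatou's lemma handles $\|u\|_2$. ∎

## 3. Escaping particles

In this section and the next we fix a solution, on which constants may depend. The force $E$ is continuous on $[0,\infty)\times(0,\infty)$. It is locally Lipschitz in $r$, because $u'=\rho-1-2u/r$. So trajectories are unique away from $x=0$, the flow preserves volume, and $f$ is transported by it.

Along a trajectory $\ell$ is constant, and
$$
\dot r=w,\qquad \dot w=\ell^2/r^3+E(t,r).
$$
Put $k=w^2/2$. Where $w\neq0$ we may use $r$ as the parameter, and then
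$$
de/dr=E,\qquad dk/dr=E+\ell^2/r^3 .
$$
For fixed $\ell$, the vector field in $(t,r,w)$ is divergence free. Its flux defines a measure $m$ on families of trajectories that does not depend on the section used to compute it:
$$
dm=\begin{cases}dr\,dw&\text{on }\{t=\text{const}\},\\ dt\,dk&\text{on }\{r=\text{const}\},\\ |\ell^2/r^3+E|\,dt\,dr&\text{on }\{w=0\}.\end{cases} \tag{3.1}
$$
On radial sets, $dx\,dv=8\pi^2\ell\,d\ell\,dr\,dw$.

**Lemma 6.** *Let $\mathcal G$ be the set of initial points whose trajectory exists for all $t\ge0$ and has a limiting kinetic energy $e_\infty$. Let $e_0$ be the initial kinetic energy. Then*
$$
\int_{\mathcal G}|F(e_\infty)-F(e_0)|^2\,dx\,dv<\infty .
$$

*Proof.* By transport and (2.2),
$$
\int_{\mathcal G}|f_{\rm in}-F(e(t))|^2\le\|f(t)-\mu\|_2^2\le C.
$$
Apply Fatou's lemma as $t\to\infty$, and combine with the same bound at $t=0$. ∎

The bound $|E|\lesssim1/r$ is not integrable, so an individual outgoing particle could still be stopped. The next lemma shows that this is rare.

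Fix $A\ge1$. Let $\ell,N>0$, $R\ge1$, $t_*\ge0$ and $0<\delta\le N^2/(4A^2)$. Let $\Gamma$ be a measurable family of trajectories with angular momentum $\ell$. Assume they cross $r=R$, all in the same direction, at times $T(R)\geq 0$, with
$$
|T(R)-t_*|\le AR/N,\qquad N/A\le|w|\le AN .
$$
Follow each one toward increasing $r$, which means backward in time if $w<0$. Let $T(r)$ be the time at which it has radius $r$. Stop when $T$ reaches $0$ or when
$$
\int_R^r\big(|E(T(\tau),\tau)|+\ell^2\tau^{-3}\big)d\tau
$$
reaches $\delta$. Let $D\le\delta$ be the final or limiting value of this integral. It bounds the total variation of both $e$ and $k$.

Call two trajectories *close* if $|T_1(r)-T_2(r)|<1$ at some radius reached by both before stopping. Put
$$
I=\iint_{\text{close pairs}}\big(|k_1(R)-k_2(R)|+\delta\big)\,dm\,dm .
$$

**Lemma 7 (escape).** *With a constant depending only on $A$ and the solution,*
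$$
\int_\Gamma D\,dm\lesssim\Big(\frac1R+\frac{\ell^2}{R^2}\Big)m(\Gamma)+R^{-1/6}\,m(\Gamma)^{1/3}I^{1/6}.
$$

*Proof.* Before stopping, $|w|\approx N$ and $|T(r)-t_*|\lesssim r/N$. For a pair of trajectories put $d=T_1-T_2$. Since $T'=\pm(2k)^{-1/2}$,
$$
|d'|\approx N^{-3}|k_1-k_2|,\qquad \int|d''|\,dr\lesssim N^{-3}\delta .
$$
For $0<\eta<1$ let $\zeta(d)=\max(-1,\min(d/\eta,1))$. Almost everywhere,
$$
(\zeta(d)d')'=\eta^{-1}\mathbf 1_{|d|<\eta}(d')^2+\zeta(d)d''.
$$
Integrating over the radii reached by both trajectories gives
$$
\eta^{-1}\int\mathbf 1_{|T_1-T_2|<\eta}\,(k_1-k_2)^2\,dr\lesssim N^3\big(|k_1(R)-k_2(R)|+\delta\big). \tag{3.2}
$$
The left side vanishes unless the pair is close.

The trajectories that reach radius $r$ fill a bounded set $\Gamma_r$ in the $(t,k)$ plane. By (3.1), $m$ is Lebesgue measure there. Let $\Lambda(t,r)$ be the length of the slice of $\Gamma_r$ at $t$. Then $\int\Lambda\,dt\le m(\Gamma)$.

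A set $J\subset\mathbb R$ of length $\Lambda$ satisfies $\iint_{J\times J}(k_1-k_2)^2\gtrsim\Lambda^4$. Integrate (3.2) over pairs and let $\eta\to0$. At each $r$ use continuity of translations in $L^2(dt\,dk)$, and then use Fatou's lemma in $r$. We obtain
$$
\iint\Lambda^4\,dt\,dr\lesssim N^3I .
$$

Now consider a block $L\le r\le2L$. There $\Lambda$ is supported in a time interval of length $O(L/N)$, and $\int_L^{2L}u^2dr\lesssim L^{-2}$ at each time. By Hölder's inequality on this region,
$$
\iint|u|\Lambda\le\Big(\iint u^2\Big)^{\frac12}\Big(\iint\Lambda\Big)^{\frac13}\Big(\iint\Lambda^4\Big)^{\frac16}\lesssim(LN)^{-\frac12}\big(L\,m(\Gamma)\big)^{\frac13}(N^3I)^{\frac16}.
$$
The right side equals $L^{-1/6}m(\Gamma)^{1/3}I^{1/6}$. Summing over $L=R,2R,4R,\dots$ bounds the contribution of $u$ to $\int D\,dm$. The terms $|q|/r^2$ and $\ell^2/r^3$ are integrated directly. ∎

## 4. Relaxation: proof of Theorem 1(b)

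Let $t_n\to\infty$. The integral of $f(t)$ against a test function supported in $\{x\neq0\}$ is uniformly Lipschitz in $t$. By Arzelà–Ascoli and Lemma 5, along a subsequence,
$$
f(t_n+\tau)\to\bar f(\tau)\ \text{ weak-}*,\qquad \|\phi(t_n+\tau)-\bar\phi(\tau)\|_X\to0,
$$
locally uniformly in $\tau\in\mathbb R$. The limit solves the Vlasov equation. Its plasma field $\bar u$ is continuous, bounded in $L^2(\mathbb R^3)$, and satisfies (2.5) uniformly in time.

**Proposition 8.** *The field $\bar u$ does not depend on time.*

*Proof.* Fix $A>1$ and let $\Omega=[-A,A]\times[1/A,A]$. Let $N$ be large, and take
$$
R=N^3,\qquad \ell\in[N/A,\,2AN].
$$
For $(\tau,p)\in\Omega$, consider the trajectory with $r=p$ and $w=0$ at time $t_n+\tau$. Its speed there is $c=\ell/p\approx N$. By (3.1), $dm\approx N^2d\tau\,dp$.

Constants may depend on $A$ but not on $N,\ell,n$. We always take $n$ large in terms of $N$.

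*Step 1: the trajectories.* Put $y=\sqrt{r^2-p^2}$. At the starting point $\dot w>0$, so the trajectory has an outgoing and an incoming branch, with times $T_\pm(r)$. On them,
$$
w^2=c^2y^2/r^2+2\int_p^rE(T_\pm(r'),r')\,dr' .
$$
For $r\le R$ the integral is $O(\log(r/p))$, which is $O((y/r)^2\log N)$. So $w$ does not vanish again, both branches reach $R$, and
$$
T_\pm(r)=t_n+\tau\pm\frac yc\Big(1+O\Big(\frac{\log N}{N^2}\Big)\Big). \tag{4.1}
$$
The kinetic energy gained between the two crossings of $r=R$ is
$$
K=\int_p^R\big[u(T_+(r),r)-u(T_-(r),r)\big]dr,\qquad |K|\lesssim\log N .
$$
Here the Coulomb terms have cancelled.

*Step 2: comparison with straight lines.* Let $K^0$ be the same integral with $T_\pm$ replaced by $T^0_\pm=t_n+\tau\pm py/\ell$. Since $\partial_tu=-j$, (4.1) gives, for almost every $r$,
$$
|u(T_\pm,r)-u(T_\pm^0,r)|\le\int_{|\sigma|\le CrN^{-3}\log N}|j(T^0_\pm+\sigma,r)|\,d\sigma .
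$$
For fixed $r$, the image of $d\tau\,dp$ under $T^0_\pm$ has density $O((1+r/N)^{-1})$. Indeed $\partial_\tau T^0_\pm=1$, and for $r\ge2A$,
$$
|\partial_pT_\pm^0|=\frac{r^2-2p^2}{\ell y}\gtrsim \frac rN .
$$
All times that occur lie within $C(1+r/N)$ of $t_n$. By (2.4), $\int_L^{2L}|j(t,r)|\,dr\lesssim L^{-1/2}$ for $L\ge1/A$, uniformly in $t$. Summing over dyadic blocks,
$$
\int_\Omega|K-K^0|\,d\tau\,dp\lesssim\sum_{L\le R}\frac{L\log N}{N^3}\,L^{-1/2}\lesssim N^{-3/2}\log N. \tag{4.2}
$$

*Step 3: beyond radius $R$.* Apply Lemma 7 to each branch, with $\delta=1$, $t_*=t_n$ and a larger constant in place of $A$. Denote the resulting variations by $D_\pm$.

Until stopping, the integral of $E$ remains $O(\log N)$, so (4.1) stays valid. For $r\ge R$ it gives
$$
T_\pm(r)=t_n\pm pr/\ell+O(rN^{-3}\log N).
$$
A close pair therefore has $|p_1-p_2|\lesssim N^{-2}\log N$. Since $k(R)=\ell^2/(2p^2)+O(\log N)$, it also has $|k_1(R)-k_2(R)|\lesssim\log N$. Hence
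$$
m(\Gamma)\lesssim N^2,\qquad I\lesssim N^4\cdot N^{-2}\log N\cdot\log N=N^2\log^2N .
$$
Lemma 7 yields $\int D_\pm\,dm\lesssim N^{1/2}\log N$, that is,
$$
\int_\Omega D_\pm\,d\tau\,dp\lesssim N^{-3/2}\log N. \tag{4.3}
$$

*Step 4: late particles gain no energy.* Let $G_n$ be the set of $(\tau,p,\ell)$ for which $D_+<1$ and $D_-<1$. Such a trajectory exists for all $t\ge0$, belongs to $\mathcal G$, and has exactly one point with $w=0$. Its initial radius is $\gtrsim Nt_n$, and $e_0,e_\infty\approx N^2$.

Fix $N$. On this range of energies $|F'|$ is bounded below. The initial points leave every compact set as $n\to\infty$. So Lemma 6 and (3.1) give
$$
\int_{G_n}|e_\infty-e_0|^2\,d\tau\,dp\,d\ell\to0\qquad(n\to\infty). \tag{4.4}
$$
Both on and off $G_n$ we have
$$
|K|\le\mathbf 1_{G_n}|e_\infty-e_0|+C(D_++D_-)\log N .
$$
As $n\to\infty$, $K^0$ converges uniformly to
$$
\bar K(\tau,p,c)=\int_p^R\big[\bar u(\tau+y/c,r)-\bar u(\tau-y/c,r)\big]dr .
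$$
Combining (4.2)–(4.4) and substituting $\ell=cp$, we get
$$
\frac1N\int_N^{2N}\!\!\int_\Omega|\bar K|\,d\tau\,dp\,dc\lesssim N^{-3/2}\log^2N .
$$
So we can choose $c=c_N\in[N,2N]$ such that
$$
c\int_\Omega|\bar K(\tau,p,c)|\,d\tau\,dp\to0\qquad(N\to\infty). \tag{4.5}
$$

*Step 5: inversion.* Let $y$ now range over $\mathbb R$, with $r=\sqrt{p^2+y^2}$. Since $|\bar u|\lesssim1/r$,
$$
\bar K=\int_{-R}^R\bar u(\tau+y/c,r)\,\frac yr\,dy+O(R^{-2}).
$$
Take $\chi\in C_c^\infty(-A,A)$ and $\omega\in C_c^\infty(1/A,A)$. Define
$$
\Psi(t,y)=\int\omega'(p)\,\bar\psi(t,r)\,dp=\int\omega(p)\,\bar u(t,r)\,\frac pr\,dp .
$$
The second form shows that $|\Psi|\lesssim(1+y^2)^{-1}$. The first shows that $\partial_y\Psi=-\int\omega'\,\bar u\,(y/r)\,dp$. Integrating by parts in $y$,
$$
\begin{aligned}
\int_\Omega\chi(\tau)\omega'(p)\bar K\,d\tau\,dp&=-\int\!\!\int_{-R}^R\chi(t-y/c)\,\partial_y\Psi(t,y)\,dy\,dt+O(R^{-2})\\
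&=-\frac1c\int\!\!\int_{-R}^R\chi'(\tau)\,\Psi(\tau+y/c,y)\,dy\,d\tau+O(R^{-2}).
\end{aligned}
$$
Multiply by $c$ and let $N\to\infty$. By (4.5) and dominated convergence, $\iint\chi'(\tau)\Psi(\tau,y)\,dy\,d\tau=0$.

Put $U(r)=\int\chi'(\tau)\bar u(\tau,r)\,d\tau$. Since $\omega$ and $A$ are arbitrary,
$$
\int_{\mathbb R}\frac{U(\sqrt{p^2+y^2})}{\sqrt{p^2+y^2}}\,dy=0\qquad\text{for all }p>0 .
$$
Set $p=\sqrt{a^2+z^2}$ with $a>0$, and integrate over $z\in\mathbb R$. The double integral converges absolutely by (2.5), and equals $2\pi\int_a^\infty U\,dr$. Hence $U=0$. As $\chi$ is arbitrary, $\partial_\tau\bar u=0$. ∎

The averages $T^{-1}\int_0^T\bar f\,d\tau$ all have plasma field $\bar u$. By convexity their energy is at most $\mathcal E(f_{\rm in})$. They solve the stationary equation up to an error $O(1/T)$ in $L^\infty$. By Lemma 5, any weak-$*$ limit as $T\to\infty$ is a stationary state with field $\bar u$ and the stated bounds. This proves Theorem 1(b). ∎

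## 5. Stationary states: proof of Theorem 1(c)

Let $f$ be a stationary state. Because of trapped particles, it need not equal $F(e+\phi)$. Put
$$
b=f-F(e+\phi),\qquad \nu=\int|b|\,dv,\qquad E_-=\max(-E,0).
$$
Write $\|\cdot\|_{p,R}$ for the $L^p$ norm over $\{|x|>R\}$.

**Lemma 9 (trapping).** *For every $R>0$, the norms $\|\phi\|_{2,R}$ and $\|b\|_{2,R}$ are finite. With absolute constants,*
$$
\|\nu\|_{2,R}\lesssim\|b\|_{2,R}^{2/3}\,\|b\|_{\infty,R}^{1/3}\,\|E_-\|_{2,R},\qquad \|\nu\|_{5/2,R}\lesssim\|b\|_{\infty,R}\,\|E_-\|_{5/3,R}^{3/2}. \tag{5.1}
$$

*Proof.* Let $\mathcal T=v\cdot\nabla_x-\nabla\phi\cdot\nabla_v$. On $\{x\ne0\}$ this vector field is divergence free and $W^{1,1}_{\rm loc}$, and $b$ is a locally bounded solution of $\mathcal Tb=0$. The DiPerna–Lions theorem [21] states that, under these conditions, $\mathcal T\beta(b)=0$ for every $\beta\in C^1$. By bounded approximation, $\mathcal T\mathbf 1_B=0$ for each level set $B=\{|b|>\lambda\}$ with $\lambda>0$.

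Within $\{r>R\}$ and outside a bounded set, $|f-\mu|>\lambda/2$ on $B$. So (2.2) and (2.3) give
$$
\int_{B\cap\{r>R\}}(1+|v|^2)\,dx\,dv<\infty .
$$
This allows us to remove cutoffs at infinity from the two test functions below.

*Square integrability.* Choose $R_0$ with $|\phi|\le1/2$ for $r\ge R_0$. Take a bounded smooth $\eta(r)$ that vanishes for $r\le R_0$ and has $0<\eta'\le1$ for $r>R_0$. Take a smooth nondecreasing $G$ that vanishes exactly on $(-\infty,1]$ and is eventually constant. Then
$$
\mathcal T\big[\eta(r)\operatorname{sign}(w)\,G(w^2/2+\phi)\big]=\eta'|w|G+\eta G'|w|\ell^2/r^3\ge0 .
$$
The integral of this function over $B$ is zero for every $\lambda$. So $b=0$ almost everywhere on $\{r>R_0,\ |w|\ge2\}$.

On the part of this set where $|v|\le3$, we have $|f-\mu|=|F(e+\phi)-F(e)|\gtrsim|\phi|$. Since $f-\mu\in L^2$, it follows that $\|\phi\|_{2,R}<\infty$. Then $\|b\|_{2,R}<\infty$ too, because $|F(e+\phi)-F(e)|\le C_R|\phi|(1+e)^{-2}$ for $r>R$.

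*Pressure balance.* Let $n$, $P$ and $P_\perp$ be the velocity integrals of $\mathbf 1_B$, $w^2\mathbf 1_B$ and $(|v|^2-w^2)\mathbf 1_B$. Testing with $\eta(r)w$, now for $\eta\in C_c^\infty(0,\infty)$, gives
$$
(r^2P)'=rP_\perp+r^2nE .
$$
Since $r^2P$ is integrable at infinity, for $r\ge R$ we obtain
$$
r^2P(r)+\int_r^\infty\tau P_\perp\,d\tau\le J:=\int_R^\infty nE_-\,\tau^2d\tau<\infty .
$$
By Chebyshev's inequality, at least half of each velocity slice of $B$ lies in the cylinder
$$
\{w^2\le4P/n,\quad |v|^2-w^2\le4P_\perp/n\}.
$$
Comparing volumes gives $n^{5/2}\le32\pi P^{1/2}P_\perp$. Therefore
$$
\|n\|_{5/2,R}^{5/2}\lesssim\int_R^\infty(rP^{1/2})(rP_\perp)\,dr\le J^{3/2}.
$$
Since $J\lesssim\|n\|_{5/2,R}\|E_-\|_{5/3,R}$, this yields
$$
\|n\|_{5/2,R}\lesssim\|E_-\|_{5/3,R}^{3/2}. \tag{5.2}
$$
Interpolation also gives $\|n\|_{2,R}^2\lesssim\|n\|_{1,R}^{1/3}J$. Now $J\lesssim\|n\|_{2,R}\|E_-\|_{2,R}$ and $\|n\|_{1,R}\le\lambda^{-2}\|b\|_{2,R}^2$. Hence
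$$
\|n\|_{2,R}\lesssim\lambda^{-2/3}\|b\|_{2,R}^{2/3}\|E_-\|_{2,R}. \tag{5.3}
$$
Finally $\nu=\int_0^\infty n\,d\lambda$. Integrating (5.2) and (5.3) over $0<\lambda<\|b\|_{\infty,R}$ proves (5.1). ∎

*Proof of Theorem 1(c).* For $r>0$,
$$
-\Delta\phi+\kappa^2\phi=h,\qquad h:=\rho-1+\kappa^2\phi=\int b\,dv+g(\phi)-1+\kappa^2\phi. \tag{5.4}
$$
Where $\phi$ is bounded, $|h|\le\nu+C\phi^2$. Let
$$
W(R)=\int_{r>R}(E^2+\kappa^2\phi^2)\,dx .
$$
By (5.1), $\|h\|_{2,R}=o(1)\,W(R)^{1/2}$ as $R\to\infty$. Multiplying (5.4) by $\phi$ and integrating,
$$
W(R)=\int_{r>R}h\phi\,dx+4\pi R^2\phi(R)E(R)\le o(1)\,W(R)-\frac{W'(R)}{2\kappa}.
$$
So $W(R)\lesssim\exp(-2\alpha R)$ for every $\alpha<\kappa$. The Sobolev and Hölder inequalities on unit shells then give, for every $\alpha<\kappa$,
$$
\|\phi\|_{\infty,R}+\|E\|_{5/3,R}\lesssim\exp(-\alpha R).
$$
The second bound in (5.1) now shows that $\int_R^{R+1}r|h|\,dr\lesssim\exp(-\beta R)$ for every $\beta<3\kappa/2$.

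The function $r\phi$ decays and solves $(r\phi)''-\kappa^2r\phi=-rh$. Thus
$$
r\phi=q_\infty\exp(-\kappa r)-\kappa^{-1}\int_r^\infty\sinh(\kappa(\tau-r))\,\tau h(\tau)\,d\tau
$$
for some constant $q_\infty$. The last term and its derivative are $O(\exp(-\beta r))$. The statement about the charge follows from $\int_{|x|<r}(\rho-1)\,dx=4\pi r^2E-\theta$. ∎

## 6. Proofs of Theorems 2 and 3

### Proof of Theorem 2

By (1.2) and the bound $s(f_*,e)\le Q\mu$, the state $f_*$ is admissible. Its force $E_*=-Q'$ is nonnegative. Indeed, $r^2E_*$ is nonincreasing because $g(Q)\le1$, and its limit is zero because $Q$ decays exponentially.

For admissible $f$, (2.1) gives
$$
s(f,e+Q)=s(f,e)-s(f_*,e)+Q(f-f_*).
$$
An integration by parts, whose boundary terms vanish by (1.2) and (2.5), gives
$$
\int Q(\rho-\rho_*)\,dx=\theta\big(\psi(0)-\psi_*(0)\big)+\int u_*(u-u_*)\,dx .
$$
Together these show that
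$$
\mathcal H_*(f)=\mathcal E(f)-\mathcal E(f_*). \tag{6.1}
$$
In particular $\mathcal E(f_*)\le\mathcal E(\mu)=0$.

*Convergence of the potential.* Assume $\varepsilon\le1$, and let $f_\infty$ be a limit state from Theorem 1(b). By (6.1), $\mathcal H_*(f_\infty)\le\varepsilon^2$. In this paragraph constants depend only on $F$ and $M$.

Put $z=\phi_\infty-Q$. By Lemmas 4 and 9, $z\in H^1$ and $|z|\lesssim1$. Also $\|\nabla z\|_2\lesssim\varepsilon$. With $b$ and $\nu$ defined from $f_\infty$,
$$
-\Delta z+g(Q)-g(Q+z)=\int b\,dv .
$$
By (2.2), $\|b\|_2\lesssim\varepsilon+\|z\|_2$, and clearly $\|b\|_\infty\lesssim1$. Since $E_*\ge0$, we have $E_-\le|\nabla z|$. Letting $R\to0$ in (5.1),
$$
\|\nu\|_2\lesssim(\varepsilon+\|z\|_2)^{2/3}\|\nabla z\|_2 .
$$
The quantity $(g(Q)-g(Q+z))z$ is nonnegative, and is $\gtrsim z^2$ for $r\ge1$. Test the equation with $z$, and use Sobolev's inequality to control $z$ on $r\le1$. We get
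$$
\|z\|_{H^1}\lesssim(\varepsilon+\|z\|_2)^{2/3}\|\nabla z\|_2 .
$$
Since $\|\nabla z\|_2\lesssim\varepsilon$, this first gives $\|z\|_2\lesssim\varepsilon$. It then gives $\|z\|_{H^1}\lesssim\varepsilon^{2/3}\|z\|_{H^1}$. For small $\varepsilon$ we conclude that $z=0$. Every limit potential is therefore $Q$, and $\|\phi(t)-Q\|_X\to0$.

*Convergence of $f$.* Let $\mathcal C$ be a compact radial subset of $\{\ell\neq0\}$, and write $H=e+Q$. In the field $E_*$, $H$ is conserved and $\ddot r\ge\ell^2/r^3$. By convexity and compactness there is $A$ with the following property. For all large $R$, the backward trajectories from $\mathcal C$ cross $r=R$ within time $AR/2$, with $2/A\le|w|\le A/2$ and $e=H-Q(R)$.

Fix a small $\delta$, and then a large $R$. Since $E(t)\to E_*$ locally uniformly, for large $t$ the true trajectories issued backward from $\mathcal C$ at time $t$ satisfy the hypotheses of Lemma 7 with $N=1$ and $t_*=t$. They also satisfy $|e(R)-H|\le\delta$, where $H$ is evaluated at the point of $\mathcal C$.

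The quantities $m(\Gamma)$ and $I$ are bounded in terms of $\mathcal C$. After integration in $\ell$, Lemma 7 shows that $D<\delta$ outside a subset of $\mathcal C$ of volume $O(R^{-1/6}/\delta)$. The remaining trajectories reach time $0$ at radius $\gtrsim t$, with $|e_0-H|\le2\delta$. Since $f$ is transported and $f_{\rm in}-\mu\in L^2$,
$$
\limsup_{t\to\infty}\int_{\mathcal C}|f(t)-F(H)|\,dx\,dv\lesssim\delta+R^{-1/6}/\delta .
$$
Let $R\to\infty$ and then $\delta\to0$. As $f$ is bounded and $\{\ell=0\}$ is null, $f(t)\to f_*$ in $L^1_{\rm loc}$. ∎

### Proof of Theorem 3

Let $|\theta|\le1$. If $f$ is admissible with $f\le F(0)$ and $\mathcal E(f)\le0$, then (2.5) gives $\mathcal H\lesssim|\theta|(\mathcal H^{1/2}+\mathcal H^{3/5})$. Hence
$$
\mathcal H(f)\lesssim\theta^2,\qquad \|\psi\|_\infty\lesssim|\theta|. \tag{6.2}
$$

(a) Apply (6.2) to $f_*$. By (6.1), $\mathcal H_*(\mu)=-\mathcal E(f_*)\lesssim\theta^2$. So Theorem 2 applies for small $\theta>0$.

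(b) Every limit state satisfies (6.2). Put $z=\phi_\infty-q\exp(-\kappa r)/r$ and $Z=\|z\|_{H^1}$, which is finite by Lemma 9. Then $(-\Delta+\kappa^2)z=h$ on $\mathbb R^3$, with $h$ as in (5.4).

Take $R=|\theta|^{1/3}$. By (2.4) and Hölder's inequality,
$$
\|h\|_{L^{6/5}(r<R)}\lesssim|\theta|R+|\theta|^{6/5}R^{7/10}\lesssim|\theta|^{4/3}.
$$
On $r>R$ we have $|\phi_\infty|\lesssim|\theta|^{2/3}$ and $|b|\lesssim1$, and also
$$
\|E\|_{2,R}\lesssim|\theta|^{5/6},\qquad \|\phi_\infty\|_{2,R}+\|b\|_{2,R}\lesssim|\theta|+Z .
$$
Using (5.1) and the embedding $L^{6/5}+L^2\subset H^{-1}$,
$$
Z\lesssim|\theta|^{4/3}+|\theta|^{5/6}(|\theta|+Z)^{2/3}+|\theta|^{2/3}(|\theta|+Z).
$$
For small $|\theta|$, Young's inequality gives $Z\lesssim|\theta|^{4/3}$. ∎

## 7. Existence: proof of Theorem 1(a)

For $n\geq2$, let $\chi=\chi_n(r)$ be smooth, equal to $1$ on $[1/n,n]$ and supported in $[1/(2n),2n]$. Take it nondecreasing on $(0,1]$ and nonincreasing on $[1,\infty)$. We first solve the problem with force $a=\chi E$.

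*Local solutions.* Consider the continuous functions $a(t,r)$ on $0\le t\le1/L$ that vanish off $\operatorname{supp}\chi$, are bounded by $L$, and are $L$-Lipschitz in $r$. They form a closed convex set in the uniform norm.

Transport $f_{\rm in}$ by such a force. Velocities change by at most $1$, so $f\le C'(1+|v|)^{-4}$ with $C'$ independent of $L$. Thus $\rho$ is bounded independently of $L$, and the new force $\chi E$ lies in the same set if $L$ is large.

This map is continuous, by continuous dependence for the flow. Its image is precompact, because $f$ is weak-$*$ equicontinuous in time and uniformly integrable in $v$. Schauder's theorem gives a local solution. It can be continued as long as $a$ stays bounded.

*Energy.* Along trajectories, (2.6) gives
$$
\frac d{dt}s(f,e)=a\,w\,(f-\mu)\le|a|\big(s(f,e)+\gamma_1(v)\big).
$$
By Gronwall's lemma and volume preservation, $\int S\,dx$ is locally bounded in time. We may therefore integrate the identity to get $\frac d{dt}\int S\,dx=\int aj\,dx$.

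By (2.4), we may also integrate the Vlasov equation in $v$, using radial cutoffs. This gives the continuity equation on $\mathbb R^3$, that is, $\partial_tu=-j$. Hence
$$
\mathcal E_\chi=\mathcal H_\chi+\theta\int_0^\infty\chi u\,dr,\qquad\text{where}\quad \mathcal H_\chi=\int\big(S+\tfrac12\chi u^2\big)dx,
$$
is conserved.

The proof of (2.5) applies to $\chi u$, with $\mathcal H_\chi$ in place of $\mathcal H$. In (2.7) one uses that $\chi$ is nonincreasing. For $r\le2$ the bound holds for $u$ itself. Since $\mathcal E_\chi(f_{\rm in})\to\mathcal E(f_{\rm in})$, it follows that $\mathcal H_\chi$ is bounded uniformly in $t$ and $n$. So the solution is global, and these field bounds are uniform.

*A uniform density bound.* Let $V(r)=q\int_r^\infty\chi\tau^{-2}d\tau$ and $H=e+V$. Along trajectories,
$$
\dot H=\chi u\,\dot r,\qquad \frac{d^2}{dt^2}\frac{r^2}2=|v|^2+\chi\,(q/r+ru).
$$
We claim that the second expression is nonnegative when $H\ge H_0$, for a constant $H_0\ge1$ independent of $n$.

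- If $q\le0$, it is at least $2H-C$. For $r\le1$ this uses $-V\ge|q|\chi(r)(1/r-1)$.
- If $q>0$, then $q/r+ru\ge0$ below some fixed radius $r_0$. For $r\ge r_0$ the expression is at least $2H-C$.

So on a time interval where $H\ge H_0$, the radius has at most two monotone pieces. We have $|\dot H|\lesssim r^{-4/5}|\dot r|$ for $r\le1$, and $|\dot H|\lesssim\sqrt H$ for $r\ge1$. Therefore $\sqrt H$ varies by at most $C(1+T)$ on any such subinterval of $[0,T]$.

Now let $t\le T$ and $|x|\ge\delta$, and let $|v|$ be large in terms of $T$ and $\delta$. The trajectory through $(t,x,v)$ has $H(0)\ge|v|^2/4$. There are two cases.

- If $e(0)\ge|v|^2/8$, then $f(t,x,v)\lesssim|v|^{-4}$.
- Otherwise $V(r(0))\ge|v|^2/8$. Then $r(0)\le8|q|/|v|^2$, and so $|x\wedge v|=\ell\le4|q|/|v|$.

The set $\{|v|\ge1:\ |x\wedge v|\le4|q|/|v|\}$ has volume $O(\delta^{-2})$. Hence $\rho\le C_{T,\delta}$ for $t\le T$ and $|x|\ge\delta$, uniformly in $n$.

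*The limit.* As in Section 4, a subsequence converges weak-$*$, locally uniformly in time. The proof of Lemma 5 gives $u_n\to u$ locally uniformly on $[0,\infty)\times(0,\infty)$ and $j_n\to j$ in distributions. It also gives $\int\chi_nu_n\,dr\to\int u\,dr$ and
$$
\mathcal E(f(t))\le\liminf\mathcal E_{\chi_n}(f_n(t))=\mathcal E(f_{\rm in}).
$$
The two equations and the bounds on $f$ and $\rho$ pass to the limit. Thus $f$ is a solution. ∎
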